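\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}
\newtheorem{theorem}{\textbf{Theorem}}[section]
\newtheorem{proposition}[theorem]{\textbf{Proposition}}
\newtheorem{lemma}[theorem]{\textbf{Lemma}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\textbf{Remark}}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ord}{\operatorname{ord}}
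\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\irr}{\mathrm{irr}}

\begin{document}
\title{Exceptional Braidings, Spinor Varieties and Torsion in Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We will compute the mean size of the faithful components of the
  $5$-torsion in class groups of cyclic quartic extensions of any number field
  containing $\sqrt{-1}$, and of the $7$-torsion for cyclic sextic extensions
  of any number field containing $\sqrt{-3}$. The answers are those predicted
  by Cohen, Lenstra and Martinet. They appear to be the first such mean values
  over number fields at a prime $p\geqslant5$ not dividing the degree. We
  deduce that the central $L$-value is nonzero for at least $3/4$ of the
  curves $y^2=x^3+mx$ over $\Q(\sqrt{-1})$, and for at least $5/6$ of the
  curves $y^2=x^3+m$ over $\Q(\sqrt{-3})$.

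  The functional equations of metaplectic Dirichlet series come from
  $R$-matrices of quantum groups. The counting problems solved here belong to
  solutions of the Yang-Baxter equation of another kind, the exceptional
  braidings whose Nichols algebras have dimensions $1280$ and $326592$. We will
  show that their arithmetic is carried by the actions of $\Sp(4)$ and $\Sp(6)$
  on the spinor varieties of dimensions $10$ and $21$.
\end{abstract}
\maketitle

\section{Introduction}

The theorem of Davenport and Heilbronn~\cite{DH} gives the mean size of the
$3$-torsion in class groups of quadratic fields, and that of
Bhargava~\cite{Bh} gives the mean size of the $2$-torsion for cubic fields.
Each confirms a case of the conjectures of Cohen, Lenstra and
Martinet~\cite{CM}, and each rests on a prehomogeneous vector space. No
such space is available for larger primes, and over number fields no mean
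value of this kind seems to be known for a prime $p\geqslant5$ not dividing the
degree.

A different supply of mean value theorems comes from the metaplectic group.
The Whittaker coefficients of its Eisenstein series are Dirichlet series in
Gauss sums, among them the $L$-functions of $n$-th order
characters~\cite{BBL}. Their functional equations yield averages and
nonvanishing theorems for $n$-th order twists~\cite{FHL}. Brubaker, Buciumas
and Bump~\cite{BBB} traced these functional equations to the Yang-Baxter
equation, by identifying the local scattering matrix with a twisted $R$-matrix
of a quantum group.

It has since become clear that braidings stand behind both subjects, through
their Nichols algebras~\cite{ETW,KS}. Sawin and Whitehead~\cite{SW} found that
the Gauss sum series over $\F_q(t)$ with finitely many functional equations
correspond essentially to the diagonal braidings with finite root system.
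Chang~\cite{Ch} related the spaces that count fields of degrees $3$, $4$ and $5$
to the Nichols algebras of $S_3$, $S_4$ and $S_5$. He suggested that a
finite-dimensional Nichols algebra should always make a counting problem
simpler. So the principle of~\cite{BBB} leads to a question: do the remaining
solutions of the Yang-Baxter equation also produce mean value theorems?

The most striking of these are the following. Let $r$ be a primitive
root modulo a prime $p$, and on the space with basis $v_a$ $(a\in\F_p)$ let
\begin{equation}\label{rmatrix}
  \check R(v_a\otimes v_b)=-\,v_{rb+(1-r)a}\otimes v_a .
\end{equation}
This is the braiding of a conjugacy class in the group $\F_p\rtimes\F_p^\times$.
For $p=3,5,7$ its Nichols algebra has dimension $12$, $1280$ and $326592$, the
last two being discoveries of Gra\~na (see~\cite{AG}). Heckenberger, Meir and
Vendramin~\cite{HMV} proved that, in characteristic zero, no other absolutely
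irreducible Yetter-Drinfeld module of prime dimension over a group has a
finite-dimensional Nichols algebra. The case $p=3$ corresponds to the theorem of
Davenport and Heilbronn. The main result of this paper is the mean value
theorem for $p=5$ and $p=7$.

Here are the precise statements. Throughout the paper
\[ (p,n)=(5,4)\quad\text{or}\quad(7,6), \]
and $F$ is a number field containing the group $\mu_n$ of $n$-th roots of unity.
It is totally complex, with $r_2$ infinite places. Fix either of the two
isomorphisms $\iota:\mu_n\to\F_p^\times$. To $m\in F^\times/F^{\times n}$ we
attach the field $K_m=F(m^{1/n})$ and the Galois character
$\chi_m(\tau)=\iota\bigl(\tau(m^{1/n})/m^{1/n}\bigr)$. Every character with
values in $\F_p^\times$ arises exactly once in this way. For a finite place $v$ with
residue cardinality $q_v$, let $e_v(m)$ be the least nonnegative residue of
$\ord_v(m)$ modulo $n$, and put
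\[ \|m\|=\prod_v q_v^{e_v(m)} . \]
A \textit{mean} will be the limit as $T\to\infty$ of the average over those $m$
with $[K_m:F]=n$ and $\|m\|\leqslant T$.

\begin{theorem}\label{classgroups}
  The mean size of the $\chi_m$-eigenspace of $\Cl(K_m)[p]$ is $1+p^{-r_2}$.
\end{theorem}

This is the value predicted by Cohen, Lenstra and Martinet; see~\cite{WW} for
their conjecture in terms of moments. Changing $\iota$ replaces $\chi_m$ by its
inverse, so both faithful characters of $\operatorname{Gal}(K_m/F)$ are covered.
For example, at least $90\%$ of the cyclic quartic extensions of $\Q(\sqrt{-1})$
have class number divisible by no higher power of $5$ than that of their quadratic
subextension.

We will prove a more general statement, with arbitrary local conditions. Let
$S$ be a finite set of places containing the infinite ones. For $v\in S$ fix a
class $m_v\in F_v^\times/F_v^{\times n}$ and a subgroup
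$\KK_v\subseteq H^1(F_v,\F_p(\chi_{m_v}))$. If $m$ has class $m_v$ at each
$v\in S$, let $\Sel(m)$ be the group of classes in $H^1(F,\F_p(\chi_m))$ that lie
in $\KK_v$ for $v\in S$ and are unramified elsewhere.

\begin{theorem}\label{selmer}
  Among the $m$ with the prescribed classes at $S$, the mean of $\#\Sel(m)$ is
  \[ 1+\prod_{v\in S}\frac{\#\KK_v}{\#H^0(F_v,\F_p(\chi_{m_v}))} . \]
\end{theorem}

This returns us to the nonvanishing of $n$-th order twists. Take
$F=\Q(\mu_n)$, let $\pi$ be a prime element of $\OO_F$ dividing $p$, and consider
the curves with complex multiplication
\[ E_m:\ y^2=x^3+mx\quad(n=4),\qquad\qquad E_m:\ y^2=x^3+m\quad(n=6). \]

\begin{theorem}\label{nonvanishing}
  Order the $n$-th power free elements $m\in\OO_F$ by norm, omitting the set of
  density zero for which the Galois action on $E_m[\pi]$ has order less than $n$. Then
  the mean size of the $\pi$-Selmer group of $E_m/F$ is $2$. The $m$ for which
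  $E_m(F)$ is finite and $L(E_m/F,1)\neq0$ have lower density at least $1-1/n$.
  The same lower bound holds among squarefree $m$.
\end{theorem}

Let us indicate where the proofs come from. The group $H=\operatorname{PSp}(n)$
has an orthogonal representation of dimension $2p$, so it acts on the spinor
variety $X$ of maximal isotropic subspaces. In Section~\ref{spinor} we will see that
it has an open orbit with stabilizer $\F_p\rtimes\F_p^\times$, and that the
inertia class along the boundary is the one in (\ref{rmatrix}). The rational
orbits are the Galois representations that we wish to count
(Section~\ref{orbits}). Points of $X$ are counted by an Eisenstein series on
$\operatorname{SO}(2p)$, and we integrate the counting function over
$H(F)\backslash H(\A)$. The main difficulty is the cusp, which has rank $2$ or
$3$. It is handled in Section~\ref{cusp} by an argument on Schubert cells that
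needs no case analysis. After a sieve (Section~\ref{sieve}), the theorems are
proved in Sections~\ref{means} and~\ref{twists}.

\begin{remark}
  The braiding (\ref{rmatrix}) is a guide, and is not used in the proofs. The
  clue that points to $X$ is numerical. The Nichols algebra has top degree $n^2$.
  This is also the total degree in $s$ of the factor
  $\prod_{0\leqslant i<n/2}\zeta(2ns-2i)$ that normalizes the Eisenstein series.
\end{remark}

Several questions remain. We do not treat the eigenspaces of unfaithful
characters, so the $5$-torsion of quadratic extensions is untouched. The
roots of unity are needed to define $X$, so we say nothing over $\Q$. Our
ordering is by $\|m\|$. For squarefree $m$ this is essentially the ordering by
discriminant, but in that subfamily we obtain only the upper bound for the
mean. Finally, the period of the Eisenstein series should have a functional
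equation exchanging the two choices of $\iota$. It would be interesting to
express its scattering matrix through (\ref{rmatrix}), in the manner of~\cite{BBB}.

We end by reviewing related work. Datskovsky and Wright~\cite{DW} extended the
theorem of Davenport and Heilbronn to all number fields, and Lemke Oliver, Wang
and Wood~\cite{LOWW} extended it to $2$-extensions. Ellenberg~\cite{El} surveys the recent
progress, including that over function fields and at primes dividing the degree.
Bhargava and Shankar~\cite{BS} computed the mean size of $5$-Selmer groups of all
elliptic curves over $\Q$. The analog of Theorem~\ref{selmer} for $3$-isogenies
of Mordell curves is due to Bhargava, Elkies and Shnidman~\cite{BES}. For
squarefree quartic twists over $\Q(\sqrt{-1})$, Castillo, de Faveri and
Dunn~\cite{CFD} recently proved nonvanishing for an unspecified positive
proportion.

Generic stabilizers on orthogonal Grassmannians are the subject of
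Rizzoli~\cite{Ri}, and we claim no novelty for the stabilizer itself. Averaging
over the group is Bhargava's method, which we use in its adelic form
(see~\cite{Po}). Orbits on a quadric were counted by Alp\"oge, Bhargava and
Shnidman~\cite{ABS}. Our sieve adapts that of Ekedahl~\cite{Ek}, which Browning
and Heath-Brown~\cite{BHB} carried over to quadrics.

\section{The spinor varieties}\label{spinor}

In this section orbits and stabilizers are taken over $\bar F$ unless we say
otherwise. Let $W$ be the symplectic space with basis $e_0,\ldots,e_{n-1}$.
We extend the indices by $e_{j+n}=-e_j$. The form is given by
$\langle e_j,e_{j+n/2}\rangle=1$, and $\langle e_j,e_k\rangle=0$ if
$k\not\equiv j+n/2$ modulo $n$. Put $\tilde H=\Sp(W)$ and
$H=\tilde H/\{\pm1\}$. The Lie algebra $\fh=\operatorname{Sym}^2W$ acts by
$(ab)w=\langle a,w\rangle b+\langle b,w\rangle a$.

Let $V=\operatorname{Sym}^2W$ if $p=5$, and let $V$ be the kernel of the contraction on
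$\wedge^2W$ if $p=7$. In both cases $\dim V=2p$. The $H$-invariant symmetric form is
\[ (ab,cd)=\langle a,c\rangle\langle b,d\rangle\pm\langle a,d\rangle\langle b,c\rangle, \]
with the upper sign for $p=5$. Writing $e_{jk}=e_j\wedge e_k$, we fix the following data.
\[
\begin{array}{|c|c|c|c|c|}
\hline
p&r&u_0&u_1&\text{where}\\
\hline
5&2&e_0e_2+\xi e_1e_3&e_3^2+\beta e_1e_2&\xi^2=-1,\quad\beta^2=-2\\
\hline
7&3&e_{03}+\xi e_{14}+\xi^2e_{25}&e_{15}+\beta e_{23}&\xi^2+\xi+1=0,\quad\beta^2=-1\\
\hline
\end{array}
\]
For the diagonal torus, the nonzero weight spaces of $V$ span a hyperbolic
space. The zero weight space is a plane containing the isotropic vector $u_0$,
which is defined over $F$. So $V$ is split over $F$.

Let $X$ be one of the two families of maximal isotropic subspaces of $V$; we
will choose it below. It is a flag variety for the split adjoint group $G$ of type
$D_p$, and
\[ N:=\dim X=p(p-1)/2=\dim H . \]
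Write $L_y$ for the subspace corresponding to $y\in X$, and $\LL$ for the line bundle
with fibers $\det L_y^*$. Then $\LL=\OO(2)$, where $\OO(1)$ is the
$\tilde H$-equivariant spinor bundle, which generates $\Pic X$. Since
$T_yX=\wedge^2L_y^*$, the anticanonical bundle is $\LL^n=\OO(2n)$. The stabilizer of a point
in $\tilde H$ acts on the fibers of $\OO(1)$ and $\LL$ by characters, which we call
$\epsilon$ and $\delta=\epsilon^2$.

The exterior product of the vector fields given by a basis of $\fh$ is an
$H$-invariant section $\Delta$ of $\LL^n$. Let $X^\circ$ be the set where $\Delta\ne0$.

\begin{proposition}\label{openorbit}
  The set $X^\circ$ is a single $H$-orbit, with stabilizer
  $\Gamma\cong\F_p\rtimes\F_p^\times$. The preimage $\tilde\Gamma$ of $\Gamma$ acts irreducibly on $W$. The character
  $\epsilon$ maps $\tilde\Gamma$ onto $\mu_{2n}$, with kernel $M$ of order $p$. The two families
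  $X$ give the two isomorphisms $\mu_n\cong\Gamma/M\to\operatorname{Aut}M=\F_p^\times$.
\end{proposition}

\begin{proof}
Let $\zeta$ be a primitive $p$-th root of unity, and define $\gamma,\sigma\in\tilde H$ by
$\gamma e_j=\zeta^{r^j}e_j$ and $\sigma e_j=e_{j+1}$. Then $\sigma^n=-1$ and
$\sigma^{-1}\gamma\sigma=\gamma^r$, and these two elements act irreducibly on $W$.
Let $V_a$ be the $\zeta^a$-eigenspace of $\gamma$ in $V$, so that $u_0\in V_0$ and
$\sigma^ju_1\in V_{r^j}$. The equations for $\xi$ and $\beta$ say that
$(u_0,u_0)=0$ and $(u_1,\sigma^{n/2}u_1)=0$. Hence
\[ L=\operatorname{span}(u_0,u_1,\sigma u_1,\ldots,\sigma^{n-1}u_1) \]
is maximal isotropic. It is stable under $\gamma$ and $\sigma$. The determinant of
$\sigma$ on $L$ is $\xi$ if $p=5$ and $-\xi^2$ if $p=7$, and so has order $n$. The other
choice of $\xi$ inverts this determinant. It also changes exactly one basis vector of $L$, so it
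moves $L$ to the other family.

\medbreak\noindent\textbf{Step 1: the torus.} A diagonal element $e_j\mapsto t_je_j$ of $\tilde H$
preserves $L$ exactly when it preserves each line spanned by a $\sigma^ju_1$. The conditions are
\[ t_0=t_1^3,\quad t_1=t_0^{-3}\qquad(p=5), \]
\[ t_0t_1=t_2^2,\quad t_1t_2=t_0^{-2},\quad t_2t_0^{-1}=t_1^{-2}\qquad(p=7). \]
The matrices of exponents have determinants $\pm10$ and $\pm14$. So the stabilizer
of $L$ in the diagonal torus is $\pm\langle\gamma\rangle$.

\medbreak\noindent\textbf{Step 2: the Lie algebra.} The stabilizer of $L$ in $\fh$ is a sum of
$\gamma$-eigenspaces. The trivial eigenspace is diagonal, so it vanishes by Step~1. The others are
permuted transitively by $\sigma$. Thus it is enough to show that an element $\vartheta$ of
eigenvalue $\zeta$ which preserves $L$ is zero.

If $p=5$ then $\vartheta=a\,e_3^2+b\,e_1e_2$ sends $e_0,e_1,e_2,e_3$ to $-be_1,-2ae_3,0,be_2$. Hence
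\[ \vartheta u_0=-2a\xi\,e_3^2+b(\xi-1)e_1e_2,\qquad \vartheta u_1=2(b-a\beta)e_2e_3 . \]
These must be multiples of $u_1$ and of $\sigma u_1=e_0^2+\beta e_2e_3$. So
$b(\xi-1)=-2a\xi\beta$ and $b=a\beta$. Then $(3\xi-1)a=0$, and $\vartheta=0$.

If $p=7$ then $\vartheta=a\,e_1e_5+b\,e_2e_3+c\,e_4^2$ sends $e_0,\ldots,e_5$ to
$-be_2,-2ce_4,-ae_1,0,ae_5,be_3$. We have $\sigma u_1=e_{02}+\beta e_{34}$ and
$\sigma^2u_1=e_{13}+\beta e_{45}$, and
\begin{gather*}
 \vartheta u_0=a(\xi-\xi^2)e_{15}+b(\xi^2-1)e_{23},\qquad
 \vartheta u_1=(b-\beta a)e_{13}-2c\,e_{45},\\
 \vartheta\sigma^2u_1=(2c-\beta b)e_{34}.
\end{gather*}
These must be multiples of $u_1$, $\sigma^2u_1$ and $\sigma u_1$. So $b=\beta\xi^2a$,
$-2c=\beta b+a$ and $2c=\beta b$. Then $(1-2\xi^2)a=0$, and again $\vartheta=0$.

Therefore $\Delta(L)\neq0$. Every orbit in $X^\circ$ is open, so there is only one, and
the stabilizer $\tilde\Gamma$ of $L$ is finite.

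\medbreak\noindent\textbf{Step 3: the finite group.} Invariance of $\Delta$ gives $\epsilon^{2n}=1$ on $\tilde\Gamma$.
Since $\delta(\sigma)$ has the even order $n$, the value $\epsilon(\sigma)$ has order $2n$. Thus
$\tilde\Gamma=M\rtimes\langle\sigma\rangle$ with $M=\ker\epsilon$, and $\epsilon(-1)=-1$. We must show that
$M=\langle\gamma\rangle$.

The centralizer of $\gamma$ in $\tilde H$ is the diagonal torus. By Step~1,
$\langle\gamma\rangle$ is therefore its own centralizer in $M$, and hence is a Sylow subgroup of $M$. As $\sigma$
induces all automorphisms of $\langle\gamma\rangle$, its normalizer in $\tilde\Gamma$ is
$\langle\gamma,\sigma\rangle$, so it is its own normalizer in $M$. By Burnside's
theorem $M$ has a normal $p$-complement.

Suppose that the complement is nontrivial. For any prime dividing its order, the number of its
Sylow subgroups is prime to $p$, so $\gamma$ normalizes one of them. Let $M'\neq1$ be the center of
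that Sylow subgroup. Then $\gamma$ fixes no nontrivial element of $M'$, and hence no nontrivial
character of $M'$. It follows that at least $p$ characters of $M'$ occur in $W$. This is impossible, because $\dim W=p-1$.
\end{proof}

From now on $X$ is the family that gives the isomorphism $\iota$. Let $D$ be the
divisor of $\Delta$, and let $D^\sm$ be its smooth locus.

\begin{proposition}\label{boundary}
  The divisor $D$ is reduced and irreducible, and $D^\sm$ is a single orbit. There
  are an embedding $\lambda:\Gm\to H$ and a morphism $x:\A^1\to X$, defined over $F$, with the
  following properties.
  \begin{enumerate}
  \item We have $\lambda(u)x(t)=x(u^nt)$, and $\delta(\lambda(u))=u$ at $x(1)$ for $u\in\mu_n$.
  \item The section $\Delta(x(t))$ vanishes only at $t=0$, to order one.
  \item The stabilizer of $x(0)\in D^\sm$ is $\lambda(\Gm)$.
  \item The stabilizer of $x(1)$ is a constant group scheme $\Gamma=M\rtimes\lambda(\mu_n)$.
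  \end{enumerate}
\end{proposition}

\begin{proof}
Since $\tilde H$ is semisimple and simply connected, the units on
$X^\circ=\tilde H/\tilde\Gamma$ are constant and
$\Pic X^\circ=\Hom(\tilde\Gamma,\Gm)\cong\Z/2n$. If the $D_i$ are the components of $D$, we get an exact sequence
\[ 0\longrightarrow\textstyle\bigoplus_i\Z D_i\longrightarrow\Pic X=\Z\longrightarrow\Z/2n\longrightarrow0 . \]
So there is one component, of degree $2n$. This is the degree of $\Delta$, so $D$ is reduced.

Let $y\in D^\sm$. The determinant $\Delta$ has nonzero differential at $y$, so $\fh\to T_yX$ has corank exactly
one. The orbit of $y$ is therefore open in $D$, which proves that $D^\sm$ is one orbit. The
stabilizer $H_y$ has dimension one; let $\vartheta$ span its Lie algebra.

Take local coordinates in which $D$ is given by $t=0$. All our vector fields are tangent to $D$, so
the $\partial/\partial t$ column of the determinant $\Delta$ is divisible by $t$. After dividing that column by $t$,
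the row of $\vartheta$ at $y$ has at most one nonzero entry. That entry is, up to sign, the eigenvalue of $\vartheta$ on the
normal line to $D$, and it cannot vanish because $(\Delta/t)(y)\ne0$. Now $d\Delta$
identifies the normal line with $\LL_y^n$, so $H_y$ acts on it by $\delta^n$. We conclude that
$\delta$ is nontrivial on $H_y^\circ$. Hence $H_y^\circ\cong\Gm$, and it is central in $H_y$.

Being reductive, $H_y$ preserves an isotropic complement to $L_y$. The maximal isotropic subspaces transverse
to this complement form an open chart of $X$, isomorphic to $T_yX$, on which $H_y$ acts linearly. Let
$x(t)$ be an $H_y$-stable line in the chart, complementary to $T_yD$. Then
$hx(t)=x(\delta(h)^nt)$. The points with $t\ne0$ form one $H_y$-orbit, so (2) holds.

The kernel $\Gamma'$ of $\delta^n$ fixes $x(1)$, and it acts by the same character $\delta$ on
every fiber $\LL_{x(t)}$. Its central subgroup $\Gamma'\cap H_y^\circ$ is cyclic and maps onto $\mu_n$.
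But a cyclic subgroup of $\F_p\rtimes\F_p^\times$ which maps onto $\F_p^\times$ has order $n$
and is its own centralizer. So $\Gamma'$ has order $n$, and $\delta:H_y\to\Gm$ is an
isomorphism. Let $\lambda$ be its inverse. This gives (1) and (3).

It remains to work over $F$. The element $-1\in\tilde H$ acts on $\OO(1)$ by $-1$, so $\epsilon$ is an isomorphism from
the stabilizer of $y$ in $\tilde H$ onto $\Gm$. The nonzero vectors in $\OO(1)|_{D^\sm}$ therefore form
an $\tilde H$-torsor. Since $H^1(F,\Sp(W))$ is trivial, we may take $y\in D^\sm(F)$, and then all
the choices above can be made over $F$. Finally, replacing $x(1)$ by
$x(c)=\lambda(c^{1/n})x(1)$ multiplies the Galois character of $M$ by $\chi_c$. So rescaling $t$ gives (4).
\end{proof}

We will identify $\Gamma$ with $\F_p\rtimes\F_p^\times$, so that $\lambda(u)=\iota(u)$ for
$u\in\mu_n$. Call a point of $X$ \textit{regular} if it lies in $X^\circ\cup D^\sm$. The
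other points form a closed set of codimension at least two. By
Proposition~\ref{boundary} the map
\begin{equation}\label{slice}
  (H\times\A^1)/\Gm\longrightarrow X,\qquad (h,t)\longmapsto hx(t),
\end{equation}
is \'etale, and it is an isomorphism over $D^\sm$. Here $u\in\Gm$ sends $(h,t)$ to $(h\lambda(u)^{-1},u^nt)$.

\section{Orbits as Galois representations}\label{orbits}

Let $k$ be $F$ or one of its completions, with absolute Galois group $G_k$. If $y\in X^\circ(k)$,
write $y=gx(1)$ with $g\in H(\bar k)$, and put $\rho_y(\tau)=g^{-1}\tau(g)$. This is a homomorphism
$G_k\to\Gamma$, well defined up to conjugacy. We will write such a homomorphism as $(c,\chi_m)$, where $c$ is a
cocycle with values in $\F_p(\chi_m)$.

\begin{proposition}\label{parametrization}
  The map $y\mapsto\rho_y$ is a bijection from $H(k)\backslash X^\circ(k)$ to the set of conjugacy classes
  in $\Hom(G_k,\Gamma)$. The stabilizer of $y$ in $H(k)$ is isomorphic to the centralizer of
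  $\rho_y$, and $\rho_{x(t)}=(0,\chi_t)$.
\end{proposition}

\begin{proof}
The orbits correspond to the kernel of $H^1(k,\Gamma)\to H^1(k,H)$. By
Proposition~\ref{openorbit}, $\tilde\Gamma$ is the fiber product of $\Gamma$ and $\mu_{2n}$
over $\mu_n$. By Kummer theory every homomorphism $G_k\to\mu_n$ lifts to a cocycle in $\mu_{2n}$.
So every $\rho$ lifts to a cocycle in $\tilde\Gamma$, and this becomes trivial in
$H^1(k,\Sp(W))=1$. Hence the kernel is everything. The Galois action on the stabilizer of $y$ is
conjugation by $\rho_y$, which gives the second statement. For the third, take $g=\lambda(t^{1/n})$.
\end{proof}

Let $X^\irr$ be the set of $y\in X^\circ(F)$ for which $\rho_y$ is surjective.

We now take $S$ large. We ask that it contain the places dividing $6p$, that $\OO_S$ be a principal ideal domain, and that the
geometry of Section~\ref{spinor} extend over $\OO_S$. In particular $G$, $H$ and $X$ have good
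reduction outside $S$, our basis of $\fh$ is an $\OO_S$-basis, $H\to X^\circ$ is a $\Gamma$-torsor,
$\Delta(x(t))$ is $t$ times a generator, and (\ref{slice}) keeps its two properties.

Let $v\notin S$. A point of $X(F_v)=X(\OO_v)$ is called \textit{regular} if its
reduction is regular. For $y\in X^\circ(F_v)$ and $j\geqslant0$, let $w_v(\rho_y,j)$ be the number of cosets
$hH(\OO_v)$ in $H(F_v)$ such that $h^{-1}y$ is regular and $\ord_v\Delta(h^{-1}y)=j$.

\begin{lemma}\label{weights}
  Let $\rho=(c,\chi_m)$. If $0\leqslant j<n$, then $w_v(\rho,j)$ equals $1$ when $j=e_v(m)$ and the
  class of $c$ is unramified, and equals $0$ otherwise. If $j\geqslant n$, then
  $w_v(\rho,j)\leqslant p\,w_v(\rho,j-n)$.
\end{lemma}

\begin{proof}
By the theorems of Lang and Hensel, the $H(\OO_v)$-orbits on $X^\circ(\OO_v)$ correspond to the classes of
unramified $\rho$. The stabilizer of such a point in $H(F_v)$ lies in $H(\OO_v)$. This settles $j=0$.

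Let $j>0$. Applying Hensel's lemma to (\ref{slice}), we see that the regular points with
$\ord_v\Delta=j$ are the $hx(t)$ with $h\in H(\OO_v)$ and $\ord_vt=j$. The pair $(h,t)$ is unique up to
$\OO_v^\times$. So $w_v(\rho,j)=0$ unless $\rho$ is conjugate to $(0,\chi_t)$ with $\ord_vt=j$. In that
case the points in question form one $H(\OO_v)$-orbit. The stabilizer of $x(t)$ in $H(\OO_v)$ has order $n$, and
Proposition~\ref{parametrization} gives its order in $H(F_v)$. Dividing,
\[ w_v(\rho,j)=\#H^0(F_v,\F_p(\chi_t))\in\{1,p\}. \]
This proves the inequality. If $0<j<n$ then $\chi_t$ is ramified and $v\nmid p$, so both $H^0$ and $H^1$ vanish,
and the first statement follows.
\end{proof}

We give $F_v$ the Haar measure for which $\OO_v$ has volume one, or twice Lebesgue measure if $v$ is complex.
The invariant volume form $\Delta^{-1}$ on $X^\circ$ pulls back, under every orbit map, to the same invariant form
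on $H$ up to sign. We use that form to define $dh$ on $H(F_v)$. For a function $\Phi$ on $X^\circ(F_v)$ put
$\Phi^H(\rho_y)=\int_{H(F_v)}\Phi(h^{-1}y)\,dh$. Then Proposition~\ref{parametrization} gives
\begin{equation}\label{mass}
  \int_{X^\circ(F_v)}\Phi\;|\Delta^{-1}|_v=\frac1{\#\Gamma}\sum_{\rho\in\Hom(G_{F_v},\Gamma)}\Phi^H(\rho).
\end{equation}
The Tamagawa measure on $H(\A)$ is $|d_F|^{-N/2}\prod_vdh_v$. The quotient $[H]=H(F)\backslash H(\A)$ has volume $2$,
by Ono~\cite{On}.

\section{Schubert cells and the cusp}\label{cusp}

Fix an adelic metric on the anticanonical bundle $\LL^n$, given outside $S$ by the integral model. For $g\in G(\A)$ and
$y\in X(F)$ put
\[ \hgt_g(y)=\prod_v\|g_v^{-1}s\|_v^{-1},\qquad 0\neq s\in\LL_y^n, \]
and write $\hgt=\hgt_1$. Then $\hgt_{g'g}(g'y)=\hgt_g(y)$ for $g'\in G(F)$, and $\hgt_{gk}\asymp\hgt_g$ for $k$ in
a compact set. If $h\in H(\A)$ and $y\in X^\circ(F)$, we may take $s=\Delta(y)$, and so
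$\hgt_h(y)=\prod_v\|\Delta(h_v^{-1}y)\|_v^{-1}$.

Rational points on flag varieties were counted by Franke, Manin and Tschinkel~\cite{FMT}, using Eisenstein series.
Peyre~\cite[Section~6]{Pe} identified the constant and proved equidistribution. For $X$ their result is the following.
If $g\in G(\A)$ and $\Phi$ is continuous on $X(\A)$, then
\begin{equation}\label{peyre}
  \lim_{T\to\infty}\frac1T\sum_{\hgt_g(y)\leqslant T}\Phi(g^{-1}y)=\frac1{2n}\int_{X(\A)}\Phi\,d\mu .
\end{equation}
Here $\mu_v=\|\Delta\|_v|\Delta^{-1}|_v$, and
\[ \mu=|d_F|^{-N/2}\,\varrho^S\prod_{v\in S}\mu_v\prod_{v\notin S}(1-q_v^{-1})\mu_v, \]
where $\varrho^S$ is the residue at $1$ of the partial zeta function $\zeta^S$ of $F$. In particular, a proper closed
subset of $X$ has $o(T)$ points of height at most $T$.

We wish to integrate (\ref{peyre}) over $[H]$, so we need a bound that is uniform in $g$. Let $A$ be a split maximal
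torus of $G$ containing the diagonal torus $A_H$ of $H$. For a real cocharacter $\nu$ of $A$, let $a_\nu$ be the
corresponding element of $A(\A)$, embedded diagonally at the infinite places. We normalize it so that
$|\alpha(a_\nu)|_\A=e^{\alpha(\nu)}$ for all characters $\alpha$.

Let $B=AU$ be any Borel subgroup containing $A$, and let $C=Uy_0$ be a Schubert cell, where $y_0$ is fixed by $A$.
Write $\kappa^+$ and $\kappa^-$ for the sums of the positive and of the negative roots that occur in $T_{y_0}X$.

\begin{lemma}\label{cells}
  For $\nu$ dominant with respect to $B$, for $k$ in a fixed compact set, and for all $T>0$,
  \[ \#\{y\in C(F):\hgt_{a_\nu k}(y)\leqslant T\}\ll T^s\,e^{\kappa^+(\nu)-s(\kappa^++\kappa^-)(\nu)} . \]
  This holds with $s=1$. If $C$ is not the open cell, it also holds with $s=1-1/(4n)$.
\end{lemma}

\begin{proof}
Write $a=a_\nu$. If $u$ lies in a compact set of representatives for $U(F)\backslash U(\A)$, then $a^{-1}ua$ is
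bounded, so $\hgt_{ua}\asymp\hgt_{ak}$. We may therefore replace $\hgt_{ak}$ by $\hgt_{ua}$ and $T$ by a constant
multiple $T'$, and integrate over $u$.

Let $U_C\subseteq U$ be the product of the root groups that occur in $\kappa^+$. It acts simply transitively on $C$, so
the integral unfolds to
\[ \vol\{u\in U_C(\A):\hgt_{ua}(y_0)\leqslant T'\}=e^{\kappa^+(\nu)}\,\mathcal V\bigl(T'e^{-(\kappa^++\kappa^-)(\nu)}\bigr). \]
Here $\mathcal V(T)=\vol\{u\in U_C(\A):\hgt_u(y_0)\leqslant T\}$. We have conjugated $u$ by $a$, and used the fact that $A$ acts
on $\LL_{y_0}^n$ by $\kappa^++\kappa^-$.

It remains to show that $\mathcal V(T)\ll T^s$. For $s=1$, read the unfolding backwards with $\nu=0$ and apply (\ref{peyre}).
For the other case we may use the standard metric. The Gindikin-Karpelevich formula then gives, up to a constant,
\[ \int_{U_C(\A)}\hgt_u(y_0)^{-s}\,du=\prod_\alpha\frac{\zeta^*(2ns-|\alpha|)}{\zeta^*(2ns-|\alpha|+1)}, \]
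with convergence when every $2ns-|\alpha|>1$. Here $\zeta^*$ is the completed zeta function and $|\alpha|$ is the height of
a root. The product is over a lower order ideal in the set of roots $\varepsilon_i+\varepsilon_j$ of $D_p$. The highest
root has height $2n-1$, and it occurs only for the open cell. For the other cells the integral converges when
$s>1-1/(2n)$, which gives the bound.
\end{proof}

The next lemma is the heart of the matter. For a cocharacter $\nu$ of $A_H$, let $d(\nu)$ be the sum of the
positive values $\alpha(\nu)$, as $\alpha$ runs through the roots of $H$.

\begin{lemma}\label{strict}
  Let $\nu\neq0$ be a cocharacter of $A_H$ that is dominant with respect to $B$. If the cell $C$ contains a point
  $y\in X^\irr$, then $-\kappa^-(\nu)<d(\nu)$.
\end{lemma}

\begin{proof}
Grade $\fg$ and $\fh$ by $\nu$. Let $Q\supseteq B$ be the parabolic subgroup of $G$ with Lie algebra
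$\fg_{\geqslant0}$, let $U_Q$ be its unipotent radical, and let $P=Q\cap H$. Put $Y=Qy_0$, which contains $C$. For $y'\in Y$ let
$T^j_{y'}$ be the image of $\fg_{\geqslant j}$ in $T_{y'}X$. Thus $T^0_{y'}=T_{y'}Y$.

The group $Q$ preserves each $\fg_{\geqslant j}$. So the codimension of $T^j_{y'}$ can be computed at $y_0$, where it is the number of
roots $\alpha$ in $T_{y_0}X$ with $\alpha(\nu)<j$. Since $y\in X^\circ$, the maps
\begin{equation}\label{filtered}
  \fh/\fh_{\geqslant j}\longrightarrow T_yX/T_y^j
\end{equation}
are surjective. Summing dimensions over $j\leqslant0$ gives $-\kappa^-(\nu)\leqslant d(\nu)$.

Suppose that equality holds. Then (\ref{filtered}) is bijective for all $j\leqslant0$. In particular $\dim Y=\dim P$, and
the maps $\fh_j\to T_y^j/T_y^{j+1}$ are bijective for $j<0$. The group $U_Q$ acts trivially on
$\fg_{\geqslant j}/\fg_{\geqslant j+1}$, so the last property holds at every point of $U_Qy$. We apply this at
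\[ y_1=\lim_{t\to0}\nu(t)y\in U_Qy . \]
There $\fh$ surjects onto $T_{y_1}X/T_{y_1}Y$, so the action map $H\times Y\to X$ is smooth at $(1,y_1)$.

The point $y_1$ is fixed by $\nu$, so it lies in $D$. The pullback of the reduced divisor $D$ under a smooth map is reduced.
By invariance, this pullback is $H\times\operatorname{div}(\Delta|_Y)$. Hence $\Delta|_Y$ vanishes to order exactly one along some divisor
of $Y$. Consequently the $\mu_n$-covering
\[ Y'=\{(y',s):y'\in Y\cap X^\circ,\ s\in\LL_{y'},\ s^n=\Delta(y')\} \]
is irreducible. The group $P$ acts on $Y'$ with finite stabilizers, and $\dim P=\dim Y'$. So the action is transitive.

It follows that $\delta$ maps $P\cap H_y$ onto $\mu_n$. This group is not all of $H_y$, because the preimage of $H_y$ is
irreducible on $W$, while $P$ is a proper parabolic subgroup. So it is a complement to the subgroup of order $p$. It is defined
over $F$, and therefore corresponds to a complement in $\Gamma$ that is normalized by the image of $\rho_y$. A complement is its own normalizer,
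so $\rho_y$ is not surjective. This is a contradiction.
\end{proof}

\begin{proposition}\label{domination}
  The function
  \[ \Xi(h)=\sup_{T>0}\;T^{-1}\,\#\{y\in X^\irr:\hgt_h(y)\leqslant T\} \]
  is integrable on $[H]$.
\end{proposition}

\begin{proof}
By reduction theory, $[H]$ is covered by a Siegel set whose elements have the form $a_\nu k$, with $\nu$ in the dominant
cone of $H$ and $k$ in a compact set. The Haar measure on it pushes forward to a measure $\ll e^{-d(\nu)}d\nu$.

Divide the dominant cone into finitely many rational polyhedral cones, each of which is dominant for some Borel subgroup $B\supseteq A$ of $G$.
On one of these cones, Lemma~\ref{cells} with $s=1$ gives
\[ \Xi(a_\nu k)\ll\sum_Ce^{-\kappa^-(\nu)}, \]
where the sum is over the cells that meet $X^\irr$. For each such cell, the linear function $-\kappa^--d$ is negative on the
extreme rays of the cone, by Lemma~\ref{strict}. So the integral converges.
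\end{proof}

\section{The sieve}\label{sieve}

We will need to impose regularity at all places outside $S$ at once. Let $Z\subseteq X$ be closed of codimension at least
two. We fix equations for $Z$ in order to reduce it modulo $v$. The choice affects only finitely many places.

\begin{proposition}\label{ekedahl}
  For large $z$,
  \[ \limsup_{T\to\infty}\frac1T\,\#\{y\in X(F):\hgt(y)\leqslant T,\ \ y\bmod v\in Z\text{ for some $v$ with }q_v>z\}\ll\frac1z . \]
\end{proposition}

\begin{proof}
We treat the places with $q_v\leqslant T^\eta$ and those with $q_v>T^\eta$ separately, for a small $\eta>0$.

\medbreak\noindent\textbf{Small places.} Let $\bar y$ be a point of $X$ over the residue field at $v$, and let $\varpi$ be a uniformizer.
Lift $\bar y$ to an isotropic summand $L$ over $\OO_v$, with an isotropic complement $L'$. In the resulting chart, the residue class of
$\bar y$ is $\varpi\OO_v^N$. Let $g\in G(F_v)$ be given by the similitude that is $1$ on $L$ and $\varpi$ on $L'$. It acts on the chart
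as multiplication by $\varpi$. Therefore $\hgt_g(y)=q_v^{-N}\hgt(y)$ whenever $y$ reduces to $\bar y$.

By reduction theory~\cite[I.2]{MW} we have $g\in G(F)a_\nu k$, with $\nu$ dominant, $|\nu|\ll\log q_v$, and $k$ in a fixed compact set. Apply
Lemma~\ref{cells}. For the open cell take $s=1$, noting that $\kappa^-=0$, and for the other cells take $s=1-1/(4n)$. This gives
\[ \#\{y\equiv\bar y:\hgt(y)\leqslant T\}\ll Tq_v^{-N}+T^{1-1/(4n)}q_v^{O(1)} . \]
For a suitable fixed $\eta$, the right-hand side is $\ll Tq_v^{-N}$ whenever $q_v\leqslant T^\eta$. Now $Z$ has $O(q_v^{N-2})$ points modulo
$v$. So the places with $z<q_v\leqslant T^\eta$ contribute $O(T/z)$.

\medbreak\noindent\textbf{Large places.} We will show, by Noetherian induction on $Z$, that the places with $q_v>T^\eta$ contribute $o(T)$.
We may assume that $Z$ is not empty.

Embed $X$ in the projective space of a half-spin representation. Up to a bounded factor, $\hgt(y)$ is the $2n$-th power of the
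projective height of the corresponding pure spinor $s$. Fix a hyperbolic basis of $V$. For a member $b$ of this basis, let $V_b$ be the span of
the basis vectors other than $b$ and its partner, and let $\Lambda$ be their $\OO_F$-span. The unipotent radical $U_b$ of the stabilizer
of the line $Fb$ is isomorphic to $V_b$. In terms of Clifford multiplication, $w\in V_b$ acts by
\[ s\longmapsto s+wbs, \]
and this preserves the standard lattice of spinors if $w\in\Lambda$. If $b\notin L_y$, the stabilizer of $y$ in $V_b$ is a maximal isotropic
subspace $L_y'$, namely the projection of $L_y\cap b^\perp$. It consists of the $w$ with $wbs=0$.

The groups $U_b$ generate $G$, so we can choose $b$ such that $Z$ is not $U_b$-stable. Let $f_i$ be integral equations for $Z$, homogeneous of
some degree $d_0$. Let $Z'\subsetneq Z$ be defined by the vanishing of all $f_i(s+wbs)$ identically in $w$. By induction, it is enough to count the
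$y$ that lie in $Z$, but not in $Z'$, modulo some large place. Call these points \textit{bad}.

Fix a large integer $R$. The constants implied below do not depend on $R$, provided that $T$ is large in terms of $R$. Let $\Lambda^*$ be the dual of $\Lambda$ under the trace of the
bilinear form. We discard the $y$ for which one of the following holds:
\begin{itemize}
\item $b\in L_y$;
\item $Z\cap U_by$ has codimension less than two in $U_by$;
\item $L'_y$ contains a nonzero vector of $\Lambda^*$ of length at most $R^2$.
\end{itemize}
These conditions are $U_b$-invariant. They confine $y$ to a proper closed subset of $X$, so we lose $o(T)$ points.

The $\Lambda$-orbit of a remaining point $y$ is identified with $\Lambda/(\Lambda\cap L_y')$. This is a lattice of rank $\ell=n[F:\Q]$ in
$(V_b/L'_y)\otimes_\Q\mathbb R$, and its dual is $\Lambda^*\cap L_y'$. By transference it has a basis $w_1,\ldots,w_\ell$ of vectors of length at most $1/R$.
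Using this basis, tile the orbit by cubes of side $R$.

Suppose that a cube contains a point of height at most $T$, with spinor $s$. The points of the cube have spinors $s+\sum_jt_js_j$, where
$s_j=w_jbs$ and $|t_j|<R$. At the infinite places the Euclidean norm of $s_j$ is $O(1/R)$ times that of $s$. So every point of the cube has height $O(T)$.
We claim that the cube contains only $O(R^{\ell-1})$ bad points. Granting this, the number of bad points of height at most $T$ is $O(T/R)+o(T)$. Since $R$ is
arbitrary, the proof will be complete.

To prove the claim, choose $s$ integral, of size $T^{O(1)}$, and primitive outside a fixed finite set of places. The polynomials
\[ \phi_i(t)=f_i\bigl(s+\textstyle\sum_jt_js_j\bigr)\in\OO_F[t_1,\ldots,t_\ell] \]
have coefficients of size $T^{O(1)}$, and their zero set $Z_0$ has codimension at least two. Let $t$ be bad because of the place $v$.
Then all the $\phi_i(t)$ vanish modulo $v$. But some $\phi_i$ is a nonzero polynomial modulo $v$, since the $s_j$ generate $\Lambda bs$. The residue characteristic is
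large, so $\phi_i(t+\theta)\not\equiv0$ modulo $v$ for some nonzero $\theta\in\{0,\ldots,d_0\}^\ell$. It suffices to count the bad points belonging to one $\theta$.

The $t$ for which the line $t+\bar F\theta$ meets $Z_0$ lie on a hypersurface of bounded degree. So the cube contains $O(R^{\ell-1})$ of them. On any other line,
the polynomials $\phi_i(t+j\theta)$ in the variable $j$ have no common root. Hence they generate an ideal of $\OO_F[j]$ that contains a nonzero constant of norm
$T^{O(1)}$. The place $v$ must divide this constant, which leaves $O(1)$ places with $q_v>T^\eta$. For each of them some $\phi_i$ is nonzero modulo $v$ on the line,
so it accounts for at most $d_0$ points of the cube on that line. Only $O(R^{\ell-1})$ such lines pass through the points of the cube, and the claim follows.
\end{proof}

\section{Mean values via rational points}\label{means}

\begin{lemma}\label{thin}
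  For each $h\in H(\A)$, the number of $y\in X(F)\setminus X^\irr$ with $\hgt_h(y)\leqslant T$ is $o(T)$.
\end{lemma}

\begin{proof}
Fix a conjugacy class of $\Gamma$, and let $v\notin S$. Consider the points of $X^\circ(\OO_v)$ for which $\rho_y$ takes Frobenius into this class. By (\ref{mass})
and Lemma~\ref{weights} they have measure at least $\vol H(\OO_v)/\#\Gamma$. This is a proportion of $\mu_v(X(F_v))$ that is bounded below independently of $v$.
Applying (\ref{peyre}) with more and more places, we find that the image of $\rho_y$ meets the class for all but $o(T)$ points. A subgroup that meets every
conjugacy class is the whole group.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{selmer}]
Put $r_v=\#\KK_v/\#H^0(F_v,\F_p(\chi_{m_v}))$. We may add a place $v$ to $S$ by dividing the family according to the class $m_v$ and taking $\KK_v$ to be the unramified
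subgroup, for which $r_v=1$. So we may assume that $S$ is as large as in Section~\ref{orbits}. Within the family, $\|m\|$ is a constant multiple of
$\|m\|^S=\prod_{v\notin S}q_v^{e_v(m)}$, and we will order by the latter.

\medbreak\noindent\textbf{Step 1: the test functions.} For $v\in S$, let $\Sigma_v$ be the set of homomorphisms $(c,\chi_{m_v})$ such that the class of $c$ lies in $\KK_v$. It is
stable under conjugation and has $p\,r_v$ elements. There are finitely many $H(F_v)$-orbits on $X^\circ(F_v)$, and they are open. So we can choose a continuous
$\Phi_v\geqslant0$, with compact support in $X^\circ(F_v)$, such that $\Phi_v^H$ is the characteristic function of $\Sigma_v$. We choose the metric at $v$ so that $\|\Delta\|_v=1$ on
the support of $\Phi_v$. By (\ref{mass}),
\begin{equation}\label{badmass}
  \int\Phi_v\,d\mu_v=r_v/n\qquad(v\in S).
\end{equation}

For $v\notin S$, let $\Phi_v$ be the characteristic function of the regular points with $\ord_v\Delta<n$. Each value of $e_v$ belongs to $n$ characters, and each character
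has $p$ cocycles whose class is unramified. So (\ref{mass}) and Lemma~\ref{weights} give
\begin{equation}\label{goodmass}
  \int\Phi_v\,d\mu_v=\vol H(\OO_v)\,\bigl(1+q_v^{-1}+\cdots+q_v^{-(n-1)}\bigr)\qquad(v\notin S).
\end{equation}

Let $\Phi=\prod_v\Phi_v$. Let $\Phi_z^+$ be the product of the $\Phi_v$ with $v\in S$ or $q_v\leqslant z$. Let $\Phi_z$ be $\Phi_z^+$ multiplied by the characteristic function of the points that are
regular at all the other places. Thus $\Phi\leqslant\Phi_z\leqslant\Phi_z^+$. For a bounded function $\Psi\geqslant0$ on $X(\A)$ put
\[ I(\Psi,T)=\int_{[H]}\ \sum_{\substack{y\in X^\irr\\ \hgt_h(y)\leqslant T}}\Psi(h^{-1}y)\,dh . \]
By Proposition~\ref{domination}, this is $\ll T\sup\Psi$.

\medbreak\noindent\textbf{Step 2: unfolding.} A surjective $\rho$ has trivial centralizer. So Proposition~\ref{parametrization} gives
\begin{equation}\label{unfold}
  I(\Phi_z,T)=c_H\sum_{\rho}\ \sum_{(j_v)}\ \prod_{v\notin S}w_v(\rho,j_v),\qquad c_H=|d_F|^{-N/2}\prod_{v\notin S}\vol H(\OO_v).
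\end{equation}
Here $\rho$ runs through the conjugacy classes of surjections $G_F\to\Gamma$ that lie in $\Sigma_v$ for every $v\in S$. The integers $j_v\geqslant0$ satisfy
$\prod q_v^{j_v}\leqslant T$, and $j_v<n$ when $q_v\leqslant z$. The same formula holds for $\Phi$, with $j_v<n$ for all $v$.

A homomorphism $(c,\chi_m)$ is surjective exactly when $[K_m:F]=n$ and the class of $c$ is nonzero. Each class contains $p$ cocycles, and $\#\Gamma=pn$. So by Lemma~\ref{weights},
\begin{equation}\label{arithmetic}
  I(\Phi,T)=\frac{c_H}{n}\sum_{\|m\|^S\leqslant T}\bigl(\#\Sel(m)-1\bigr),
\end{equation}
the sum being over our family.

\medbreak\noindent\textbf{Step 3: the limit.} The function $\Phi_z^+$ is continuous. So by (\ref{peyre}), Lemma~\ref{thin} and dominated convergence,
\[ \lim_{T\to\infty}\frac{I(\Phi_z^+,T)}T=\frac{\vol[H]}{2n}\int\Phi_z^+\,d\mu=\frac1n\int\Phi^+_z\,d\mu . \]

For fixed $h$ and large $z$, the component $h_v$ lies in $H(\OO_v)$ whenever $q_v>z$, and so it preserves regularity. Also $\hgt_h\asymp\hgt$. We may therefore apply Proposition~\ref{ekedahl} to the set of points
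that are not regular. Using Proposition~\ref{domination} again, with Fatou's lemma for the upper limit, we get
\[ \lim_{z\to\infty}\ \limsup_{T\to\infty}\ \frac{I(\Phi_z^+-\Phi_z,T)}T=0 . \]

Finally, the difference between $I(\Phi_z,T)$ and $I(\Phi,T)$ consists of the terms of (\ref{unfold}) in which some $j_v\geqslant n$. The inequality in Lemma~\ref{weights} gives
\[ I(\Phi_z-\Phi,T)\leqslant p\sum_{q_v>z}I(\Phi_z,Tq_v^{-n})\ll T/z . \]

Letting $z\to\infty$, we conclude that $I(\Phi,T)/T$ tends to $\frac1n\int\Phi\,d\mu$. By (\ref{badmass}), (\ref{goodmass}) and (\ref{arithmetic}), this says that
\begin{equation}\label{numerator}
  \sum_{\|m\|^S\leqslant T}\bigl(\#\Sel(m)-1\bigr)\sim\frac{\varrho^S\,T}{n^{\#S}\,\zeta^S(n)}\prod_{v\in S}r_v .
\end{equation}

\medbreak\noindent\textbf{Step 4: the size of the family.} Since $\OO_S$ is principal, each $n$-th power free ideal of $\OO_S$ comes from $\#(\OO_S^\times/\OO_S^{\times n})=n^{\#S}$ classes $m$.
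We detect the local conditions by the characters of $\prod_{v\in S}F_v^\times/F_v^{\times n}$, a group of order $n^{2\#S}$. The characters that are nontrivial on $\OO_S^\times$ contribute nothing.
Each of the others defines a Hecke character $\psi$, and contributes a constant multiple of $L^S(s,\psi)/\zeta^S(ns)$ to the Dirichlet series of the family. Only the trivial character gives a pole at $s=1$.
The $m$ with $[K_m:F]<n$ number $O(T^{1/2})$. Hence the number of $m$ in the family with $\|m\|^S\leqslant T$ is asymptotic to
\[ \frac{\varrho^S\,T}{n^{\#S}\,\zeta^S(n)} . \]
Comparing this with (\ref{numerator}) proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classgroups}]
Let $S$ be the set of infinite places. For each of these, $\KK_v=0$ and $\#H^0=p$. Since $[K_m:F]$ is prime to $p$, restriction to $K_m$ and class field theory identify $\Sel(m)$ with the group of
Galois equivariant homomorphisms $\Cl(K_m)\to\F_p(\chi_m)$. This has the same order as the $\chi_m$-eigenspace of $\Cl(K_m)[p]$. Now apply Theorem~\ref{selmer}.
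\end{proof}

A nontrivial eigenspace has order at least $p$, so at most a proportion $p^{-r_2}/(p-1)$ of the eigenspaces are nontrivial. For $p=5$ and $F=\Q(\sqrt{-1})$ this proportion is $1/20$.
Using both choices of $\iota$ gives the figure of $90\%$ stated in the introduction.

\begin{remark}\label{squarefree}
The squarefree $m$ are contained in the family of those that are squarefree at finitely many given places. Theorem~\ref{selmer} applies to the larger family, and the relative density of
the smaller one tends to $1$ as the set of places grows. Since $\#\Sel(m)-1\geqslant0$, the value in Theorem~\ref{selmer} is an upper bound for the upper limit of the averages over squarefree $m$.
\end{remark}

\section{Nonvanishing via Selmer groups}\label{twists}

Let $F=\Q(\mu_n)$. The $n$-th power free elements of $\OO_F$ represent each class in $F^\times/F^{\times n}$ exactly once, and $\|m\|$ is the norm of the representative. We will use the following theorem of
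Rubin~\cite[Theorem~11.1]{Ru}. Let $E$ be an elliptic curve over an imaginary quadratic field $F$, with complex multiplication by $\OO_F$. If $L(E/F,1)=0$, then either $E(F)$ is infinite, or
the $\mathfrak p$-primary part of the Tate-Shafarevich group is infinite for every prime $\mathfrak p$ of $F$ not dividing $\#\OO_F^\times$.

\begin{proof}[Proof of Theorem~\ref{nonvanishing}]
The curve $E_m$ is the twist of $E_1$ by the Kummer class of $m$, under an identification of $\mu_n$ with $\operatorname{Aut}E_1=\OO_F^\times$. This group maps isomorphically onto
$(\OO_F/\pi)^\times=\F_p^\times$. So for one choice of $\iota$ we have
\[ E_m[\pi]\cong\F_p(\chi_{m_0m}), \]
where $\chi_{m_0}$ is the character of $E_1[\pi]$. Let $S$ consist of the places dividing $6p$ and the infinite place. Then $\chi_{m_0}$ is unramified outside $S$. We divide the $m$ into finitely many families
according to their classes at $S$. In each family $\|m_0m\|$ is a constant multiple of $\|m\|$.

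Let $v\notin S$. If $\ord_v(m)=0$, then $E_m$ has good reduction, and the image of $E_m(F_v)/\pi$ in $H^1(F_v,E_m[\pi])$ is the unramified subgroup. Otherwise $\chi_{m_0m}$ is ramified and the whole cohomology
group vanishes. So the $\pi$-Selmer group is $\Sel(m_0m)$, with $\KK_v=E_m(F_v)/\pi$ for $v\in S$. These subgroups depend only on the family.

If $v$ is finite, $E_m(F_v)$ contains an $\OO_F$-submodule of finite index isomorphic to $\OO_v$. Therefore
\[ \frac{\#\bigl(E_m(F_v)/\pi\bigr)}{\#E_m(F_v)[\pi]}=\#(\OO_v/\pi\OO_v), \]
which is $p$ at the place $\pi$ and $1$ at the other finite places. At the infinite place the ratio is $1/p$. The product of these ratios is $1$, so by Theorem~\ref{selmer} the mean size of the Selmer group is $2$.

A nontrivial Selmer group has at least $p$ elements. So the $m$ for which it is nontrivial have upper density at most $1/(p-1)=1/n$. By Remark~\ref{squarefree}, the same is true among squarefree $m$.
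When the Selmer group is trivial, $E_m(F)$ is finite and the $\pi$-primary part of the Tate-Shafarevich group is zero. Since $\pi$ does not divide $n$, Rubin's theorem then gives $L(E_m/F,1)\neq0$.
\end{proof}

\end{document}
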